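\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\dal}{\square}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\db}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\J}{{\mathcal J}}
\newcommand{\D}{{\mathcal D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\title[The weak null condition for multiple speeds]
{Global existence and asymptotic behavior for quasilinear wave systems with multiple propagation speeds under the weak null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study quasilinear systems of wave equations with distinct propagation speeds in three space dimensions, whose coefficients depend on the unknown itself. When the quadratic terms are of the types $u\,\pa^2u$ and $\pa u\,\pa u$, we prove that the weak null condition is necessary and sufficient for all small solutions to be global with $\pa u=O(\ve/t)$. The existence theorem contains both the multiple speed theorem of Yokoyama and Sideris--Tu and the scalar theorem of Lindblad. We also determine the asymptotic behavior. Even if every self-interaction is null, the solution need not be asymptotically free, because the tail produced by one wave displaces the light cone of another by a multiple of $\log t$.
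\end{abstract}
\maketitle

\section{Introduction}
This paper deals with small solutions of
\begin{align}
&\dal_{c_j}u_j=F_j(u,\pa u,\pa^2u)\quad\text{in }(0,\infty)\times\R^3,\label{sys}\\
&u_j(0)=\ve f_j,\quad \pa_tu_j(0)=\ve g_j\qquad(1\le j\le N),\label{data}
\end{align}
where $\dal_c=\pa_t^2-c^2\Delta$, $0<c_1<\dots<c_N$, $f,g\in C_0^\infty(\R^3;\R^N)$, and $\pa=(\pa_a)_{0\le a\le3}=(\pa_t,\nabla_x)$. Repeated indices $a,b,b'$ are summed from $0$ to $3$. The system is quasilinear and symmetric:
$$
F_j=\sum_l\gamma_{jl}^{ab}(u,\pa u)\pa_a\pa_bu_l+B_j(u,\pa u),\qquad
\gamma_{jl}^{ab}=\gamma_{lj}^{ab}=\gamma_{jl}^{ba},
$$
with $\gamma$ and $B$ smooth near the origin. We suppose throughout that
\begin{equation}\label{non}
F_j=\sum_{k,l}\Bigl(h_{jkl}^{ab}u_k\,\pa_a\pa_bu_l+p_{jkl}^{abb'}\pa_au_k\,\pa_b\pa_{b'}u_l+q_{jkl}^{ab}\pa_au_k\,\pa_bu_l\Bigr)+H_j,
\end{equation}
where $h,p,q$ are constants, $H$ vanishes to third order at the origin, and $H(u,0,0)=O(|u|^4)$. We write $r=|x|$, $\omega=x/r$, and $\vec\omega_j=(\omega_{j,a})_{0\le a\le3}=(-c_j,\omega)$.

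Suppose first that $h=0$. The null condition of Klainerman \cite{Kl} and Christodoulou \cite{Ch} then takes the form
\begin{equation}\label{null}
p_{jjj}^{abb'}\omega_{j,a}\omega_{j,b}\omega_{j,b'}=q_{jjj}^{ab}\omega_{j,a}\omega_{j,b}=0,\qquad\omega\in\Sp^2,\ 1\le j\le N.
\end{equation}
Yokoyama \cite{Yo} and Sideris--Tu \cite{ST} proved that it gives global existence for small $\ve$. Kubota--Yokoyama \cite{KuY} allowed $u$ in the higher order terms, and Katayama--Yokoyama \cite{KaY} allowed certain quadratic terms containing $u$, under further structural assumptions. Such terms are delicate. Ohta \cite{Oh} found that small solutions of
\begin{equation}\label{ohta}
\dal_{c_1}u_1=u_2\,\pa_tu_1,\qquad\dal_{c_2}u_2=(\pa_tu_1)^2
\end{equation}
can blow up, although this system has no self-interaction. For $h=0$ and $H=0$, Katayama \cite{Ka} showed that under \eqref{null} each $u_j$ is {\it asymptotically free}, meaning that $\|\pa(u_j-u_j^+)(t)\|_{L^2}\to0$ for some finite energy solution of $\dal_{c_j}u_j^+=0$. He also showed that a term $(\pa_tu_k)^2$ in the $j$-th equation can make $u_j$ itself decay more slowly than a free wave. This leads to the question of what happens when the slowly decaying part of $u$ enters the principal part of the system.

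For a single speed, the terms $u\,\pa^2u$ have a long history. Lindblad \cite{Li92} conjectured global existence for $\mathsf g^{ab}(u)\pa_a\pa_bu=0$ and treated a radial model. Alinhac \cite{Al03} removed the symmetry for that model, and Lindblad \cite{Li08} proved the conjecture. The asymptotics were found by Deng--Pusateri \cite{DP} and Yu \cite{Yu}. Lindblad--Rodnianski \cite{LR03} introduced the {\it weak null condition} to cover this equation and the Einstein equations, whose quadratic terms are of the types $u\,\pa^2u$ and $\pa u\,\pa u$. Its sufficiency has been established under additional structure; see \cite{LR10} and Keir \cite{Ke}, and see Metcalfe--Rhoads \cite{MR} for almost global existence with $u$-dependent nonlinearities. For several speeds, the global results beyond the null condition that we know of concern special semilinear systems (Pusateri--Shatah \cite{PS}, Hidano--Yokoyama--Zha \cite{HYZ}).

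Our purpose is to treat \eqref{sys} with no condition on $h$. Three obstacles appear that are absent from \cite{Li08}.
\begin{itemize}
\item The energy of one component may grow like $t^{c\ve}$. It then produces in the other components a tail that is larger than $1/t$ and reaches the other light cones.
\item The energy estimate involves the undifferentiated top order quantity on every cone. The Hardy inequality of \cite{Li08} does not control it, because the solution does not vanish outside the slower cones. The energy and the tail feed each other with a factor $t^{c\ve}$, so Gronwall's lemma alone gives no polynomial bound.
\item Each component needs its own energy weight, while the principal part is not diagonal.
\end{itemize}
We take from \cite{Li92,Al01,Al03,Li08} the integration along curved characteristics, the weight built from an approximate eikonal function with its Poincar\'e inequality, and the ordering of the commuted energies. A weight growing outside the cone was used in \cite{LR10}. The main new step is to show that the tail is smoother than the energy that produces it, which breaks the feedback. We also show that the size of the tail is insensitive to the displacement of the cones.

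\section{Main Results}
\subsection{Global existence}
We define
$$
\lambda_{jk}(\omega)=\frac{h_{jkj}^{ab}\omega_{j,a}\omega_{j,b}}{2c_j},\qquad
\kappa_j(\omega)=-\frac{q_{jjj}^{ab}\omega_{j,a}\omega_{j,b}}{2c_j^2},\qquad
\J=\{j;\ \lambda_{jj}\not\equiv0\}.
$$
Thus $\J$ lists the components whose self-interaction $u_j\pa^2u_j$ is not null.

\begin{theorem}\label{T1}
Assume \eqref{null}, and assume that
\begin{equation}\label{comp}
p_{jkl}^{abb'}=0\quad\text{whenever $k\in\J$ or $l\in\J$}.
\end{equation}
Let $f,g\in C_0^\infty(\R^3;\R^N)$ and $\delta>0$. If $\ve$ is small enough, then \eqref{sys}--\eqref{data} has a unique global smooth solution, and
$$
|u(t,x)|\le C\ve(1+t)^{-1+\delta},\qquad|\pa u(t,x)|\le C\ve(1+t)^{-1}.
$$
\end{theorem}

Condition \eqref{comp} is empty if $p=0$, and also if $\J=\emptyset$. The case $h=0$ contains the existence theorem of \cite{Yo,ST} for distinct speeds. The case $N=1$, $p=0$ contains that of \cite{Li08} for a scalar unknown.

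Let $p=0$. The ansatz $u_j=r^{-1}U_j(\log t,r-c_jt,\omega)$ leads to H\"ormander's reduced equations \cite{Ho}
\begin{equation}\label{red}
\pa_s\pa_\sigma U_j+c_j^{-1}\lambda_{jj}U_j\pa_\sigma^2U_j=\kappa_j(\pa_\sigma U_j)^2,\qquad U_j=0\ \text{for large }\sigma.
\end{equation}
Following \cite{LR03}, we say that the weak null condition holds if, for small data in $C_0^\infty(\R\times\Sp^2)$, these equations have smooth solutions for all $s\ge0$ whose derivatives grow at most exponentially.

\begin{theorem}\label{T2}
Let $p=0$. The following are equivalent.
\begin{enumerate}
\item[(i)] The weak null condition holds.
\item[(ii)] $\kappa_j\equiv0$ for all $j$.
\item[(iii)] For all $f,g\in C_0^\infty$ there is $C$ such that, for all small $\ve$, the solution is global and $|\pa u|\le C\ve(1+t)^{-1}$.
\end{enumerate}
\end{theorem}

As an example, take the nonrelativistic sigma model with Lagrangian
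$$
\frac12\sum_{k,l}\bigl(A_{kl}(u)\pa_tu_k\pa_tu_l-A'_{kl}(u)\nabla u_k\cdot\nabla u_l\bigr),
$$
where $A,A'$ are symmetric, $A(0)=I$ and $A'(0)=\operatorname{diag}(c_j^2)$. If $c_j(u)^2$ are the eigenvalues of $A^{-1}A'$, then $\lambda_{jk}=\pa_{u_k}c_j(0)$ and $\kappa_j=-\lambda_{jj}/(2c_j)$. So (iii) holds exactly when $\pa_{u_j}c_j(0)=0$ for every $j$.

We do not prove that blow-up occurs when (ii) fails, and we do not know whether \eqref{comp} can be dropped. General terms $u\,\pa u$ cannot be added to \eqref{non}, in view of \eqref{ohta}.

\subsection{Asymptotic behavior}
Let $U_j^0(\sigma,\omega)$ be the Friedlander radiation field of the free wave $u_j^0$ with speed $c_j$ and data $(f_j,g_j)$, that is, the limit of $ru_j^0$ along $r=c_jt+\sigma$. It is smooth and compactly supported, and it vanishes identically only if $f_j=g_j=0$ (see \cite[Section 3]{Ka}). We put $\jb z=(1+|z|^2)^{1/2}$ and
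$$
\tau_{jk}^{ab}=q_{jkk}^{ab}-h_{jkk}^{ab},\qquad\tau_{jk}(\omega)=\tau_{jk}^{ab}\omega_{k,a}\omega_{k,b}.
$$

\begin{theorem}\label{T3}
Under the assumptions of Theorem \ref{T1}, the following hold for small $\ve$.

{\rm(1)} For each $j$ there are a continuous function $P_j(\rho,\omega)=O(\jb\rho^{-1+\delta})$ and a phase $\rho_j(t,x)=r-c_jt+O(\ve t^\delta)$ such that, for large $t$,
\begin{equation}\label{as1}
r\,\pa u_j=\ve\,\vec\omega_jP_j(\rho_j,\omega)+O(\ve t^{-1+\delta})\quad\text{if }|r-c_jt|\le t^{1/2}.
\end{equation}
The $L^2$ norm of $\pa u_j(t)$ outside this region is $O(\ve t^{-1/4+\delta})$. As $\ve\to0$, $P_j$ tends pointwise to $\pa_\sigma U_j^0$. If $j\in\J$ and $(f_j,g_j)\ne0$, then $\|\pa u_j(t)\|_{L^2}$ grows at least like $t^{c\ve}$ for some $c>0$.

{\rm(2)} Let $\J=\emptyset$. Then there are continuous functions $\widetilde P_j\in L^2(\R\times\Sp^2)$ with
\begin{equation}\label{as2}
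\lim_{t\to\infty}\bigl\|\pa u_j-\ve\,\vec\omega_jr^{-1}\widetilde P_j\bigl(r-c_jt-\ve^2\Theta_j(\omega)\log t,\omega\bigr)\bigr\|_{L^2}=0.
\end{equation}
To define $\Theta_j$, put $e_l(\omega)=\int\widetilde P_l(\sigma,\omega)^2d\sigma$, and let $\mathcal U_k$ be the solution, vanishing for $t<0$, of
\begin{equation}\label{tail}
\dal_{c_k}\mathcal U_k=\sum_l\tau_{kl}(\omega)e_l(\omega)r^{-2}\delta_0(r-c_lt),
\end{equation}
where $\delta_0$ is the Dirac mass. Then $\mathcal U_k$ is continuous for $t>0$, $0<r\ne c_kt$, and
$$
\Theta_j(\omega)=\sum_{k\ne j}\lambda_{jk}(\omega)\,\mathcal U_k(1,c_j\omega).
$$
The component $u_j$ is asymptotically free if and only if $\Theta_je_j\equiv0$.
\end{theorem}

If $h=0$, then $\Theta_j=0$, and we recover the asymptotic freeness proved in \cite{Ka}. For $h\ne0$ it can fail without any self-interaction. The next example should be compared with \eqref{ohta}.

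\begin{corollary}\label{C4}
Let $c_1<c_2$ and $f,g\in C_0^\infty(\R^3;\R^2)$ with $(f_1,g_1)\ne0$. For all small $\ve$, the solution of
$$
\dal_{c_1}u_1=u_2\,\Delta u_1,\qquad\dal_{c_2}u_2=(\pa_tu_1)^2
$$
with data \eqref{data} is global and has bounded energy, but $u_1$ is not asymptotically free.
\end{corollary}

Section \ref{S3} contains the linear estimates. Theorem \ref{T1} is proved in Sections \ref{S4} and \ref{S5}, Theorem \ref{T2} in Section \ref{S6}, and the remaining results in Section \ref{S7}. We write $X\les X'$ for $X\le CX'$.

\section{Estimates for Linear Wave Equations}\label{S3}
\subsection{Vector fields}
Let $S=t\pa_t+r\pa_r$, $\Omega=x\times\nabla_x$, $\Gamma=(S,\Omega)$ and $Z=(\Gamma,\pa)$. We put $|\phi|_m=\sum_{|\alpha|\le m}|Z^\alpha\phi|$. The commutators $[Z,\pa]$ are constant combinations of $\pa$, and $\dal_cZ^\alpha=\widehat Z^\alpha\dal_c$, where the hat means that $S$ is replaced by $S+2$. We use the notation
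$$
\|\phi\|=\|\phi(t)\|_{L^2(\R^3)},\quad\|\phi\|_\omega=\|\phi(t,r\,\cdot)\|_{L^2(\Sp^2)},\quad\sigma_j=r-c_jt,\quad w=\min_j\jb{\sigma_j}.
$$
The solution of $\dal_c\phi=\psi$ with zero data is denoted by $\dal_c^{-1}\psi$. We fix $\chi\in C_0^\infty((-5,5);[0,1])$ with $\chi=1$ on $[-4,4]$.

In this section $c$ is one of the speeds, $\sigma=r-ct$, and $L=\pa_t+c\pa_r$. Except in Lemma \ref{Ltr}, functions are smooth and vanish for $r\ge2c_Nt+M$, with $M$ fixed. The following inequalities are known:
\begin{gather}
\|\jb\sigma\pa^2\phi\|\les\||\pa\phi|_1\|+\jb t\|\dal_c\phi\|,\label{KS}\\
\jb r|\phi|\les\||\phi|_2\|,\label{Sob0}\\
\jb t^{1/2}\jb r^{1/2}\jb\sigma^{1/2}|\phi|+\jb r\jb\sigma|\pa\phi|\les\||\phi|_2\|+\|\jb\sigma|\pa\phi|_2\|,\label{Sob}\\
\jb t|\dal_c^{-1}\psi(t,x)|\les\int_0^t\!\!\int|\psi(s,y)|_3\,\frac{dy\,ds}{\jb y}.\label{KSS}
\end{gather}
The first is due to Klainerman--Sideris \cite{KS}, the next two are weighted Sobolev inequalities (see \cite{KS,Si,ST}), and the last is due to Keel--Smith--Sogge \cite{KSS} (see \cite{So} for this form). We also use the identity
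\begin{equation}\label{polar}
(\pa_t-c\pa_r)L(r\phi)=r\dal_c\phi+c^2r^{-1}\Delta_\omega\phi,\qquad\Delta_\omega=\Omega\cdot\Omega.
\end{equation}

\begin{lemma}\label{LD}
Suppose that $|\phi|_5\le\jb s^{-1}$ and $|\dal_c\phi|_3\le\jb s^{-1}\jb r^{-1}w^{-1}$ at all times $s\le t$. Then, at time $t$,
$$
\jb t|L(r\phi)|+\jb t^{1/2}\jb r^{1/2}\jb\sigma|\pa\phi|\les\log(2+t).
$$
\end{lemma}
\begin{proof}
We may take $t$ large. Integrate \eqref{polar} backward along the line $r+cs=\text{const}$ until it leaves the support. On this segment $s\approx t$, and $|r^{-1}\Delta_\omega\phi|\les\jb r^{-1}|\phi|_2$. This gives the bound for $L(r\phi)$. The identities $\sigma\pa_r=S-tL$ and $\nabla_x=\omega\pa_r-r^{-1}\omega\times\Omega$ now bound $\pa\phi$. The same argument applies to $Z^\alpha\phi$ for $|\alpha|\le3$, so
$$
\jb r\jb\sigma|\pa\phi|_3\les\log t.
$$
This suffices for $r\ge2ct/5$. For $\phi'=\chi(10r/(ct))\phi$ it yields
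$$
\||\pa\phi'|_3\|+t\||\dal_c\phi'|_2\|\les t^{-1/2}\log t.
$$
By \eqref{KS} and \eqref{Sob}, $t\jb r^{1/2}|\pa\phi|\les t^{-1/2}\log t$ for $r\le2ct/5$.
\end{proof}

\subsection{A wave near a cone of another speed}
The next lemma allows for rays tangent to the cone.

\begin{lemma}\label{Ltr}
Let $c'>0$ and $c'\ne c$. For $T\ge1$ and $\phi\in L^2(\R^3)$,
$$
\int_T^{2T}\!\!\int_{|r-c't|\le t^{1/2}}|e^{\pm ict|D|}\phi|^2dx\,dt\les T^{1-1/120}\|\phi\|^2.
$$
\end{lemma}
\begin{proof}
We take $T$ large and the minus sign. Since $\int_{|x|=r}|\psi|^2dS\le2\|\psi\|\|\nabla\psi\|$, the frequencies $|\xi|\le T^{-3/4}$ contribute $O(T^{3/4})\|\phi\|^2$. So we assume that $\widehat\phi$ vanishes there.

Put $d=T^{-1/120}$ and $a_t(x)=\chi((r-c't)/(d^2T))$. After rescaling $x$ by $T$, the $H^3$ norm of $a_t$ is $O(d^{-6})$. Hence $\int|\xi||\widehat{a_t}|d\xi\les T^{-1}d^{-6}$, and Young's inequality gives
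\begin{equation}\label{comm}
\|[a_t,m(D)]\|_{L^2\to L^2}\les T^{-1}d^{-6}\operatorname{Lip}(m).
\end{equation}
The same holds for $a_t^2$.

Choose $O(d^{-14})$ directions $\nu\in\Sp^2$ and real multipliers $m_\nu$ supported in the convex cones $|\xi/|\xi|-\nu|\le d^7$. We can arrange that $\operatorname{Lip}(m_\nu)\les d^{-7}T^{3/4}$ and $\sum m_\nu^2\le1$, with equality for $|\xi|\ge T^{-3/4}$. Put $\phi_\nu=m_\nu(D)\phi$. By \eqref{comm},
$$
\|a_te^{-ict|D|}\phi\|^2=\sum_\nu\|a_te^{-ict|D|}\phi_\nu\|^2+O(d^{-27}T^{-1/4})\|\phi\|^2,
$$
and $d^{-27}T^{-1/4}\le d$. On the cone around $\nu$, the function $|\xi|-\nu\cdot\xi$ has Lipschitz constant at most $d^7$. Extend it to a real function $\psi_\nu$ on $\R^3$ with the same constant, and apply \eqref{comm} to $m=e^{-ict\psi_\nu}$. We get
$$
\|a_te^{-ict|D|}\phi_\nu\|\le\|a_t(\cdot+ct\nu)\phi_\nu\|+Cd\|\phi_\nu\|.
$$
If $a_t(x+ct\nu)\ne0$, then $|x+ct\nu|^2-c'^2t^2=O(d^2T^2)$. The left side is a quadratic polynomial in $t$ with leading coefficient $c^2-c'^2\ne0$. So, for each $x$, these times form a set of measure $O(dT)$. Integrating in $t$ and summing over $\nu$ finishes the proof.
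\end{proof}

\subsection{Smoothing of the tail}
For fixed $t$ we put
$$
[\psi]=\int_0^t\!\!\int_0^\infty r'\|\psi(s,r'\,\cdot)\|_{L^2(\Sp^2)}\,dr'ds.
$$

\begin{lemma}\label{Ltail}
{\rm(1)} We have $r\|\dal_c^{-1}\psi\|_\omega\les[\psi]$.

{\rm(2)} Suppose that $\psi=\widehat\Gamma\psi'$ for one of the fields $\Gamma$, and that $|\psi|\le\jb s^{-1/2}\jb{r'}^{-1/2}w^{-3/4}\psi_*$ at each point $(s,r'\omega)$. Let $R$ be large, $t\ge R^4$, and $2R\le r-c_jt\le3R$ for some $j$. Then
$$
r\|\dal_c^{-1}\psi\|_\omega\les R^9[\psi']+\Bigl(\sup_{s\le2R^3}\|\psi_*(s)\|+R^{-1/8}\sup_{s\le t}\|\psi_*(s)\|\Bigr)\log t.
$$
\end{lemma}
\begin{proof}
Put
$$
z_1=r'+c(t-s)-r,\quad z_2=r+c(t-s)-r',\quad z_3=r+r'-c(t-s),
$$
and $D=\{(s,r');\ s,z_1,z_2,z_3\ge0\}$. On $D$ define $\vartheta\in[0,\pi]$ by $\cos\vartheta=1-z_1z_2/(2rr')$. Let $\Pi_\ell$ be the projection onto the spherical harmonics of degree $\ell$, and let $\mathsf P_\ell$ be the Legendre polynomial. The formulas of Kirchhoff and Funk--Hecke give
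\begin{equation}\label{Leg}
r\,\Pi_\ell\dal_c^{-1}\psi(t,r\,\cdot)=\frac1{2c}\iint_D\mathsf P_\ell(\cos\vartheta)\,r'\,\Pi_\ell\psi(s,r'\,\cdot)\,dr'ds.
\end{equation}
Since $|\mathsf P_\ell|\le1$, Minkowski's inequality proves (1).

For (2), take a smooth $\chi_1$ with $0\le\chi_1\le1$, $\chi_1=0$ on $(-\infty,1]$ and $\chi_1=1$ on $[2,\infty)$. Put
$$
\varphi=\chi_1(Rz_1/s)\,\chi_1(Rz_2/t)\,\chi_1(Rz_3/s)\,\chi_1(s/R^3),
$$
which has compact support in the interior of $D$. We split \eqref{Leg} by means of $\varphi$ and $1-\varphi$. Recall that $r'\les s$ on the part of the support of $\psi$ where $s\ge1$.

Where $\varphi\psi\ne0$, Heron's formula gives
$$
\sin^2\vartheta=\frac{z_1z_2z_3(z_1+z_2+z_3)}{4r^2r'^2}\ge\frac{z_1z_2z_3}{2rr'^2}\gtrsim R^{-3}.
$$
By Bernstein's inequality $|\mathsf P_\ell(\cos\vartheta)|\le(\ell\sin\vartheta)^{-1/2}$, the degrees $\ell>R^4$ contribute $O(R^{-1})[\psi]$. The degrees $\ell\le R^4$ contribute $O(R^4)[\psi']$ if $\Gamma$ is a rotation. If $\Gamma=S=s\pa_s+r'\pa_{r'}$, we integrate by parts. We have $|Sz_i|\les s$, hence $|S\varphi|+|S\cos\vartheta|\les R$ on the region of integration. Also $|\mathsf P_\ell'|\le\ell^2$. So the contribution is $O(R^9)[\psi']$.

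Since $\int\jb{r'}^{-1}w^{-5/4}dr'\les\jb s^{-1}$, the Schwarz inequality gives
$$
\int_{w\ge A}r'\|\psi\|_\omega\,dr'\les A^{-1/8}\jb s^{-1}\|\psi_*(s)\|,\qquad A\ge1.
$$
This bounds $R^{-1}[\psi]$. It also bounds the parts of the integral with $1-\varphi$ where $s\le2R^3$ or $w\ge R$.

In the remaining part of $D$ we have $|r'-c_ms|\le R\le s/R$ for some $m$, and one of the inequalities $z_1\le2s/R$, $z_2\le2t/R$, $z_3\le2s/R$ holds. These imply, respectively,
\begin{gather*}
|(c_m-c)s-(r-ct)|\le3s/R,\qquad|(c_m+c)s-(r+ct)|\le3t/R,\\
|(c_m+c)s+(r-ct)|\le3s/R.
\end{gather*}
Each defines a set of $ds/s$-measure $O(R^{-1})$, which is acceptable, except for the first when $c_m=c$. That case does not occur. Indeed $z_1=(r'-cs)-(r-ct)$ is then negative if $c_j=c$, and satisfies $|z_1|\gtrsim t$ if $c_j\ne c$.
\end{proof}

\section{Decay Estimates}\label{S4}
We begin the proof of Theorem \ref{T1}. Define
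\begin{align*}
E_{m,n}(t)&=\sup_{s\le t}\sum_{|\alpha|\le m,\,|\beta|\le n}\|\pa\pa^\alpha\Gamma^\beta u(s)\|,\\
Y_n(t)&=\sup_{s\le t,\ r>0}\ \sum_{|\beta|\le n}r\|\Gamma^\beta u(s,r\,\cdot)\|_{L^2(\Sp^2)}.
\end{align*}
We fix a small $\delta>0$, and then take $\ve$ small depending on $\delta$ and the data. Multiplicative constants may depend on $\delta$ and the data, but not on $\ve$ or on the time interval. {\it In exponents such as $C\delta$ and $C\delta^{3/2}$, the constant $C$ is also independent of $\delta$.} Factors $t^{O(\ve)}$ will be bounded by $t^{\delta^2}$.

Suppose that $u$ is a smooth solution on $[0,T]$ with
\begin{equation}\label{boot}
\sum_{n\le100}E_{102-n,n}(t)+Y_{100}(t)+\jb t\,\||u(t)|_{60}\|_{L^\infty}\le\ve^{3/4}\jb t^\delta.
\end{equation}
We shall prove that the left side is $O(\ve\jb t^{C\delta^{3/2}})$. For small $\delta$ and $\ve$ this improves \eqref{boot}. Global existence then follows from the local theory (\cite[Theorem 6.4.11]{Ho}, whose proof applies to symmetric systems) and a continuity argument.

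Since $\gamma$ is small, $u$ vanishes for $r\ge2c_Nt+M$. All the auxiliary waves below have Cauchy data that are $O(\ve)$ in $C_0^\infty$. Such data contribute $O(\ve\jb t^{-1})$ pointwise, and we do not mention them again. In each product arising from $Z^\alpha F$ with $|\alpha|\le102$, at most one factor carries more than $51$ of the fields. We call factors with at most $51$ fields {\it low}. With $\db\phi^2=\int_0^\infty\sup_\omega|\phi(t,r\omega)|^2dr$ we have
\begin{equation}\label{prod}
\|\phi\,\Gamma^\beta u\|\le\db\phi\,Y_{|\beta|},\qquad\int_0^\infty r\|\phi\psi\|_\omega\,dr\le\db\phi\,\|\psi\|.
\end{equation}

\subsection{Rough estimates}
\begin{lemma}\label{Lrough}
For $|\beta|\le100$ and $|\alpha|+|\beta|\le101$,
\begin{equation}\label{r1}
\|\pa\pa^\alpha\Gamma^\beta u\|+\jb t\|\pa^\alpha\Gamma^\beta F\|+\jb t^2\|\pa^\alpha\Gamma^\beta H\|\les\ve\jb t^{C\delta}.
\end{equation}
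Moreover $|u|_{93}\les\ve\jb t^{-1+C\delta}$, and for $|\alpha|\le88$,
\begin{equation}\label{r2}
\jb t\,|(\pa_t+c_j\pa_r)(rZ^\alpha u_j)|+\jb t^{1/2}\jb r^{1/2}\jb{\sigma_j}|\pa Z^\alpha u_j|\les\ve\jb t^{C\delta}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{boot}, $\||F|_{57}\|\les\ve^{3/2}\jb t^{-1+C\delta}$. So \eqref{KS} and \eqref{Sob} give $\db{|\pa u|_{55}}\les\ve^{3/4}\jb t^{-1+C\delta}$. Consider a product in $\pa^\alpha\Gamma^\beta F$. If its highest factor contains a $\pa$, we put that factor in $L^2$ and the others in $L^\infty$. Otherwise we use \eqref{prod}. In this case the other factors include either a differentiated one or at least three undifferentiated ones. This proves the bounds for $F$ and $H$ in \eqref{r1}, and the energy inequality for $\dal_{c_j}$ proves the bound for $u$.

Next, \eqref{KS}--\eqref{Sob}, the bound for $Y_{100}$ and Sobolev's inequality yield
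$$
\jb r|u|_{97}+\jb t^{1/2}\jb r^{1/2}w^{1/2}|\pa u|_{97}+\jb rw|\pa^2u|_{97}\les\ve^{3/4}\jb t^{C\delta}.
$$
Hence $|F|_{96}\les\ve^{3/2}\jb t^{C\delta}\jb r^{-2}w^{-1}$, and \eqref{KSS} gives the bound for $|u|_{93}$. With this bound we find $|F|_{91}\les\ve^{3/2}\jb t^{-1+C\delta}\jb r^{-1}w^{-1}$. Now Lemma \ref{LD} gives \eqref{r2}.
\end{proof}

\subsection{Characteristic coordinates}
Let
$$
\D_j=\{t\ge t_1,\ |\sigma_j|\le t^{1/2}\},\qquad\D_j'=\{t\ge t_1,\ |\sigma_j|\le6t^{1/2}\}.
$$
The constant $t_1$ is so large that in $\D_j'$ we have $r\approx t$, and $|\sigma_k|\approx t$ for $k\ne j$. We fix $j$ and put
$$
\sigma=\sigma_j,\quad L=\pa_t+c_j\pa_r,\quad V=\tfrac12(\pa_r-c_j^{-1}\pa_t)(ru_j),\quad\lambda=\sum_k\lambda_{jk}(\omega)u_k.
$$
In $\D_j'$ the fields $S,\Omega,L,\pa_r$ define norms equivalent to $|\cdot|_m$. In the coordinates $(t,\sigma,\omega)$ they read $t\pa_t+\sigma\pa_\sigma$, $\Omega$, $\pa_t$, $\pa_\sigma$. We write $\phi=O_*(A)$ if $|\phi|_{85}\les\ve t^{C\delta}A$.

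By Lemma \ref{Lrough}, the following hold in $\D_j'$. We have $u=O_*(t^{-1})$ and $V=O_*(\jb\sigma^{-1})$. For $k\ne j$, $\pa u_k$ and $\pa^2u_k$ are $O_*(t^{-2})$. Finally,
\begin{equation}\label{frame}
r\pa_au_j=\omega_{j,a}V+O_*(t^{-1}),\qquad r\pa_a\pa_bu_j=\omega_{j,a}\omega_{j,b}\pa_rV+O_*(t^{-1}).
\end{equation}
Inserting these relations in \eqref{polar}, and using the condition on $p$ in \eqref{null}, we obtain
\begin{equation}\label{transp}
(L+\lambda\pa_r)V=\kappa_jt^{-1}V^2+O_*(t^{-2}).
\end{equation}
From $\sigma\pa_rV=SV-tLV$ and \eqref{frame} we also get
\begin{equation}\label{Vr}
\pa_rV=O_*(\jb\sigma^{-2}),\qquad t\pa_ru_j=c_j^{-1}V+O_*(t^{-1}).
\end{equation}

Put $\widetilde\lambda=\chi(t^{-1/2}\sigma)\lambda$ and $\mu=t\pa_r\widetilde\lambda$. For $\rho\in\R$ define $\zeta(t,\rho,\omega)$ by
$$
\pa_t\zeta=\widetilde\lambda\big|_{\sigma=\rho+\zeta},\qquad\zeta(t_1,\rho,\omega)=0.
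$$
For a function $\phi$ we write $\phi^*(t,\rho,\omega)=\phi|_{\sigma=\rho+\zeta}$. Then
\begin{equation}\label{Q}
Q:=1+\pa_\rho\zeta=\exp\int_{t_1}^t\mu^*\,\frac{ds}s>0,
\end{equation}
so $\rho$ can be regarded as a function of $(t,x)$. For functions of $(t,\rho,\omega)$ the fields $Z$ are $t\pa_t+\rho\pa_\rho$, $\Omega$, $\pa_t$, $\pa_\rho$. The chain rule reads
\begin{equation}\label{chain}
Z(\phi^*)=(Z\phi)^*+\zeta_Z\,(\pa_r\phi)^*,\qquad(\pa_r\phi)^*=Q^{-1}\pa_\rho\phi^*,
\end{equation}
where $\zeta_Z=Z\zeta-\zeta$ for the scaling field and $\zeta_Z=Z\zeta$ for the others.

\begin{lemma}\label{Lchar}
We have $|\zeta|_{85}\les\ve t^{C\delta}$. There is a constant $K$ such that
\begin{gather}
|V^*|_{80}+\jb\rho|\pa_\rho V^*|_{80}\les\ve\jb\rho^{-1+C\delta}\qquad(|\rho|\le3t^{1/2}),\label{c1}\\
|Q|_{80}+|Q^{-1}|_{80}\les t^{\delta^2},\qquad|\pa_\rho\log Q|\le K\ve\jb\rho^{-7/4}\log t.\label{c2}
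\end{gather}
Furthermore, on $[0,T]\times\R^3$,
\begin{equation}\label{Phi}
\Phi:=|\pa u|+\sum_{k\notin\J}|\pa^2u_k|\les\ve\jb t^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Clearly $|\zeta|\les\ve t^{C\delta}$. Put $t_\rho=\max\{t_1,\rho^2/9\}$. For $t\ge t_\rho$ we have $\widetilde\lambda^*=\lambda^*$. Since $\kappa_j=0$, \eqref{transp} gives $|\pa_tV^*|\les\ve t^{-2+C\delta}$ there. Integrating from $t_\rho$, we get $|V^*|\les\ve\jb\rho^{-1+C\delta}$. Together with \eqref{r2}, used for $|\sigma|\ge t^{1/2}$, this proves $|\pa u_j|\les\ve\jb t^{-1}$ and $|\mu|\les\ve$.

Apply $Z^\alpha$ to $\pa_t\zeta=\widetilde\lambda^*$. By \eqref{chain}, $\pa_tZ^\alpha\zeta$ equals $t^{-1}\mu^*Z^\alpha\zeta$ plus terms bounded by $\ve t^{-1+C\delta}$ times a polynomial in lower derivatives of $\zeta$. Induction and Gronwall's lemma give the bound for $|\zeta|_{85}$. It follows that $\phi\mapsto\phi^*$ preserves all the $O_*$ estimates, with $\jb\sigma$ replaced by $\jb\rho$. In particular
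\begin{equation}\label{Vt}
\pa_tV^*=O_*(t^{-2})\qquad(t\ge t_\rho).
\end{equation}
At $t=t_\rho\approx\jb\rho^2$ we have $V^*=O_*(\jb\rho^{-1})$ and $\pa_\rho V^*=O_*(\jb\rho^{-2})$. Integration of \eqref{Vt} proves \eqref{c1}.

For $t\ge t_\rho$, \eqref{Vr} gives
\begin{equation}\label{mu}
\mu^*=c_j^{-1}\lambda_{jj}V^*+O_*(t^{-1}).
\end{equation}
For $t\le t_\rho$ we use $\mu=O_*(\jb\sigma^{-1})$ and $\pa_r\mu=O_*(\jb\sigma^{-2})$. Thus $\mu^*$ satisfies the bounds \eqref{c1} for all $\rho$, and \eqref{c2} follows from \eqref{Q}.

If $j\notin\J$, then $|\mu|\les\ve t^{-1/2+C\delta}$. Hence $Q\approx1$ and $|\pa_rV|\les\ve$ in $\D_j$. By \eqref{frame} and \eqref{r2}, this completes the proof of \eqref{Phi}.
\end{proof}

The condition $\kappa_j=0$ is used nowhere else in Sections \ref{S4} and \ref{S5}.

\subsection{Improved estimates}
We use $u_k\pa_a\pa_bu_l=\pa_a(u_k\pa_bu_l)-\pa_au_k\pa_bu_l$ and
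$$
2\pa_a\phi\,\pa_b\pa_{b'}\phi=\pa_b(\pa_a\phi\,\pa_{b'}\phi)+\pa_{b'}(\pa_a\phi\,\pa_b\phi)-\pa_a(\pa_b\phi\,\pa_{b'}\phi)
$$
to write
\begin{equation}\label{dec}
F_j=\pa_aG_j^a+F_j^{\rm I}+F_j^{\rm II}+H_j,\qquad F_j^{\rm II}=\sum_k\tau_{jk}^{ab}\pa_au_k\pa_bu_k.
\end{equation}
Here $G$ consists of terms $u\,\pa u$ and $\pa u\,\pa u$, while $F^{\rm I}$ consists of terms $\pa u_k\pa u_l$ and $\pa u_k\pa^2u_l$ with $k\ne l$. By Lemma \ref{Lrough},
\begin{equation}\label{decb}
|G|_{80}\les\frac{\ve\jb t^{-1+C\delta}}{\jb r\,w},\qquad\int\bigl(|F^{\rm I}|_{80}+|H|_{80}\bigr)\frac{dx}{\jb r}\les\ve\jb t^{-2+C\delta}.
\end{equation}

\begin{lemma}\label{Lsharp}
For each $j$ we have $|\zeta|\les\ve t^{C\delta^{3/2}}$ and
$$
\jb t|u_j|_{70}+\jb t^{1/2}\jb r^{1/2}\jb{\sigma_j}^{3/4}|\pa u_j|_{70}\les\ve\jb t^{C\delta^{3/2}}.
$$
\end{lemma}
\begin{proof}
We first move the source $F_j^{\rm II}$ back to the undisplaced cones, at the cost of a divergence. Fix $k$, use the coordinates attached to the $k$-th cone, and put
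$$
A=\chi_k\,r^2\tau_{jk}^{ab}\pa_au_k\pa_bu_k,\qquad\chi_k=\chi(4t^{-1/2}\sigma_k)\bigl(1-\chi(t/t_1)\bigr).
$$
By \eqref{frame}, $A=\chi_k\tau_{jk}(\omega)V^2+O_*(t^{-1})$. Define
$$
\widetilde A(t,\sigma,\omega)=(QA^*)\big|_{\rho=\sigma},\qquad\Xi(t,\sigma,\omega)=-\int_\sigma^{\sigma+\zeta(t,\sigma,\omega)}A(t,\sigma',\omega)\,d\sigma'.
$$
Then $A=\widetilde A+\pa_r\Xi$, so that $r^{-2}A=r^{-2}\widetilde A+\operatorname{div}(\omega r^{-2}\Xi)$. Lemma \ref{Lchar} gives
$$
|\widetilde A|_{80}\les\ve t^{\delta^2}\jb\sigma^{-3/2},\qquad|\Xi|_{80}\les\ve t^{C\delta}\jb\sigma^{-2}.
$$
By \eqref{r2}, the part of $F_j^{\rm II}$ removed by the cut-offs has integral $O(\ve\jb t^{-3/2+C\delta})$ against $dx/\jb r$, and so do its derivatives. Therefore $F_j=\pa_a\widetilde G^a+\widetilde F$, where $\widetilde G$ obeys the bound for $G$ in \eqref{decb}, and
$$
\int|\widetilde F|_{80}\frac{dx}{\jb r}\les\ve\jb t^{-1+\delta^2}.
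$$

Let $\phi^a=\dal_{c_j}^{-1}\widetilde G^a$. By \eqref{KSS} and Lemma \ref{LD},
$$
|u_j-\pa_a\phi^a|_{77}\les\ve\jb t^{-1+\delta^2},\qquad|\pa\phi^a|_{72}\les\ve\jb t^{-1/2+C\delta}\jb r^{-1/2}\jb{\sigma_j}^{-1}.
$$
Put $\eta=\delta^{1/2}$, which exceeds $C\delta$. We have shown, for every $j$, that
\begin{equation}\label{off}
|u_j|_{72}\les\ve\jb t^{-1+\delta^2}\quad\text{if }|\sigma_j|\ge t^\eta/2.
\end{equation}

Now we work in $\D_j'$. If $k\ne j$, or if $k=j$ and $|\rho|\ge t^\eta$, then \eqref{chain}, \eqref{r2} and \eqref{off} give
$$
|u_k^*|_{72}\les(|u_k|_{72})^*+t^{C\delta}(|\pa u_k|_{71})^*\les\ve t^{-1+\delta^2}.
$$
For $|\rho|\le t^\eta$, \eqref{Vr} and Lemma \ref{Lchar} give
$$
|\pa_\rho u_j^*|_{72}=|Q(\pa_ru_j)^*|_{72}\les\ve t^{-1+\delta^2}\jb\rho^{-1+C\delta}.
$$
Integrating from $\rho=t^\eta$, we obtain $|u^*|_{72}\les\ve t^{-1+C\delta\eta}$ throughout $\D_j'$. The equation $\pa_t\zeta=\widetilde\lambda^*$ then gives $|\zeta|_{72}\les\ve t^{C\delta\eta}$.

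Solving \eqref{chain} for $(Z\phi)^*$ and iterating, we find $(|\phi|_{70})^*\les t^{C\delta\eta}|\phi^*|_{70}$. Also $\jb\rho^{-1}\les t^{C\delta\eta}\jb\sigma^{-1}$. We apply this to $u_j$ and $V$, and use \eqref{c1} and \eqref{frame}, to get the assertion in $\D_j$. Outside $\D_j$ it follows from \eqref{off} and Lemma \ref{Lrough}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}
Fix $t_*\le T$ and put $\Lambda=(2+t_*)^{\delta^{3/2}}$. We write $X\lea X'$ for $X\les\Lambda^CX'$, with $C$ independent of $\delta$. In this section $t\le t_*$, $E_{m,n}=E_{m,n}(t_*)$ and $Y_n=Y_n(t_*)$. Quantities with a negative index are zero. In view of Lemma \ref{Lsharp} and \eqref{Phi}, the theorem will follow from
\begin{equation}\label{goal}
E_{m,n}+Y_n\lea\ve\qquad(n\le100,\ m+n\le102).
\end{equation}

By Lemma \ref{Lsharp}, a low factor $\phi$ satisfies $|\phi|\lea\ve\jb t^{-1}$, and also $\db\phi\lea\ve\jb t^{-1}$ if it contains a $\pa$. Let $\|\cdot\|_{\D_k}$ be the $L^2$ norm on a time slice of $\D_k$. Let $\mathcal R$ be the identity or an operator $\pa_i\pa_{i'}\Delta^{-1}$ with $1\le i,i'\le3$. Duhamel's formula, \eqref{r1} and Lemma \ref{Ltr}, applied on dyadic time intervals, give
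\begin{equation}\label{trans}
\int_{t_1}^{t_*}t^{-1+1/500}\|\mathcal R\,\pa\pa^\alpha\Gamma^\beta u_l\|_{\D_k}\,dt\les\ve\qquad(k\ne l,\ |\alpha|\le1,\ |\beta|\le100).
\end{equation}

\subsection{The commuted equations}
Let $v=\pa^\alpha\Gamma^\beta u$ with $|\alpha|=m$ and $|\beta|=n$. Then
\begin{equation}\label{veq}
\dal_{c_j}v_j-\sum_l\gamma_{jl}^{ab}\pa_a\pa_bv_l=\mathcal F_j^1+\mathcal F_j^2+\mathcal F_j^3,
\end{equation}
where $\mathcal F^2=0$ if $n=0$, and
\begin{gather*}
|\mathcal F^1|\les\Phi\sum_{|\alpha'|=m}|\pa\pa^{\alpha'}\Gamma^\beta u|,\qquad|\mathcal F^2|\les|\Gamma^\beta u|\,|\pa^{m+2}u|,\\
\|\mathcal F^3\|\lea\jb t^{-1}\bigl(\ve+E_{m-1,n}+E_{m+1,n-1}+Y_{n-1}\bigr).
\end{gather*}
Indeed, $\mathcal F^1$ collects the quadratic terms with a factor $\pa^{m+1}\Gamma^\beta u$. The other factor is $\pa u$ for the terms with coefficients $h$ and $q$. For those with coefficients $p$ it is $\pa^2u_k$, where $k\notin\J$ by \eqref{comp}. The terms $\Gamma^\beta u\,\pa^{m+2}u$ form $\mathcal F^2$. In every other quadratic term both factors are controlled by the norms listed for $\mathcal F^3$, and we estimate a low factor in $L^\infty$ or by \eqref{prod}. The terms from $H$ are $O(\ve\jb t^{-2+C\delta})$ in $L^2$, as in Lemma \ref{Lrough}.

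In the same way $\|\mathcal F^2\|\lea\jb t^{-1}(Y_n+E_{m+1,n-1})$. By \eqref{comp} and \eqref{Phi}, $|\pa\gamma|\les\ve\jb t^{-1}$. So the energy inequality for symmetric systems gives $E_{0,0}\lea\ve$ and
\begin{equation}\label{Emn}
E_{m,n}\lea\ve+E_{m-1,n}+E_{m+1,n-1}+Y_n.
\end{equation}

\subsection{The undifferentiated quantities}
\begin{lemma}\label{LY}
We have $Y_n\lea\ve+E_{0,n}$. Moreover, let $v=\Gamma^\beta u$ with $|\beta|=n\ge1$, let $R$ be large, and put
$$
\bar v(t,\omega)=\frac1R\int_{2R\le\sigma_j\le3R}v(t,r\omega)\,dr.
$$
Then for $t\ge R^4$ and every $j$,
\begin{equation}\label{vbar}
t\|\bar v\|_{L^2(\Sp^2)}\lea R^9(\ve+E_{0,n-1})+R^{-1/8}E_{0,n}.
\end{equation}
\end{lemma}
\begin{proof}
Let $|\beta|\le n$, and write $\widehat\Gamma^\beta\pa_aG_k^a=\pa_aG_{k,\beta}^a$, where $G_{k,\beta}$ is a combination of the $\Gamma^{\beta'}G_k$ with $|\beta'|\le n$. By \eqref{dec}, $\Gamma^\beta u_k=v^1+v^2+v^3$ with
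$$
v^1=\pa_a\dal_{c_k}^{-1}G_{k,\beta}^a,\qquad v^2=\dal_{c_k}^{-1}\widehat\Gamma^\beta F_k^{\rm II},\qquad\dal_{c_k}v^3=\widehat\Gamma^\beta(F_k^{\rm I}+H_k).
$$
The energy inequality, Lemma \ref{Ltail} (1) and \eqref{prod} give
\begin{equation}\label{v123}
\|v^1\|\lea E_{0,n}+Y_n,\qquad r\|v^2\|_\omega\lea E_{0,n},\qquad r\|v^3\|_\omega\les\ve.
\end{equation}
To check the last bound, consider a term of $\widehat\Gamma^\beta F^{\rm I}$ whose low factor $\phi$ is a derivative of $u_l$. On $\D_l$ we use $\db\phi\les\ve t^{-1+C\delta}$ and apply \eqref{trans} to the other factor. The restriction of $\phi$ to the complement of $\D_l$ has $\db\cdot$-norm $O(\ve\jb t^{-5/4+C\delta})$. For $H$ we use \eqref{r1} and $\int r\|\psi\|_\omega dr\les\jb t^{1/2}\|\psi\|$.

For any function $\phi$ and any $A\ge1$,
$$
r\|\phi\|_\omega\le\frac1A\int_r^{r+A}r'\|\phi(t,r'\,\cdot)\|_{L^2(\Sp^2)}\,dr'+A^{1/2}\|\pa_r\phi\|.
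$$
With \eqref{v123} this gives $Y_n\lea A^{-1/2}Y_n+\ve+A^{1/2}E_{0,n}$. Taking $A=C\Lambda^C$ with $C$ large, we obtain the first assertion.

In \eqref{vbar}, $v^1$ contributes $\lea R^{-1/2}(\ve+E_{0,n})$, and $v^3$ contributes $O(\ve)$. For $v^2$ we use Lemma \ref{Ltail} (2). There $\psi'=\widehat\Gamma^{\beta'}F_k^{\rm II}$ with $|\beta'|=n-1$, so $[\psi']\lea E_{0,n-1}$. By Lemma \ref{Lsharp} we may take $\psi_*=C\Lambda^C\sum_{|\beta''|\le n}|\pa\Gamma^{\beta''}u|$. By \eqref{r1}, $\|\psi_*(s)\|\lea R\ve$ for $s\le2R^3$. This proves \eqref{vbar}.
\end{proof}

The bound $Y_n\lea\ve+E_{0,n}$ cannot be used to close \eqref{Emn} with $m=0$. We shall use the small factor $R^{-1/8}$ in \eqref{vbar} instead.

\subsection{The weighted energy}
\begin{lemma}\label{Lkey}
Let $1\le n\le100$. If $E_{1,n-1}+Y_{n-1}\lea\ve$, then $E_{0,n}\lea\ve$.
\end{lemma}
\begin{proof}
Let $R$ be large, with $|\zeta|\le R/2$ for all cones and all $t\le t_*$. We shall prove
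\begin{equation}\label{key}
E_{0,n}\lea R^9\ve+R^{-1/8}E_{0,n},
\end{equation}
with constants independent of $R$. By Lemma \ref{Lsharp} we may take $R=C\Lambda^C$ with $C$ large, and this gives the lemma. The times $t\le t_0:=R^4$ are covered by \eqref{r1}. So let $t_0\le t\le t_*$. Fix $j$, and let $v=\Gamma^\beta u$ with $|\beta|=n$.

{\it Step 1: the weight.} Let $\bar\rho$ be $\rho$ truncated to $[-4R,4R]$, and let $\bar\rho_+=\max\{\bar\rho,0\}$. With $K$ from \eqref{c2}, put
$$
W_0=\exp\Bigl(K\ve\log t\int_{-\infty}^{\bar\rho}\jb s^{-7/4}ds\Bigr),\qquad W=(1+\bar\rho_+)^{3/2}W_0.
$$
The set $|\rho|\le4R$ lies in $\D_j$, so $W$ extends to a Lipschitz function of $(t,x)$ which depends only on $t$ on either side of this set. As a function of $(t,\rho)$ it satisfies
$$
1\le W\lea R^{3/2},\qquad0\le\pa_\rho W\lea R^{3/2},\qquad|\pa_tW|\les\ve t^{-1}W.
$$
By \eqref{c2}, $W_0/Q$ is nondecreasing in $\rho$ on $[-4R,4R]$.

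Write $\mathsf g^{ab}\pa_a\pa_b=\dal_{c_j}-\gamma_{jj}^{ab}\pa_a\pa_b$, and define
$$
I^a=\mathsf g^{ab}\pa_bv_j\,\pa_tv_j-\tfrac12\delta_0^a\,\mathsf g(dv_j,dv_j),\qquad\mathcal E(t)=\int WI^0dx\approx\int W|\pa v_j|^2dx.
$$
Then $\pa_aI^a=(\mathsf g^{ab}\pa_a\pa_bv_j)\pa_tv_j+O(\ve t^{-1}|\pa v_j|^2)$. In $\D_j$ consider the covector
$$
\xi=-Q\,d\rho=(c_j+\lambda,\ -\omega+r^{-1}\nabla_\omega\zeta).
$$
By \eqref{frame} and \eqref{null}, $\gamma_{jj}^{ab}\xi_a\xi_b=2c_j\lambda+O(t^{-2+C\delta})$. Hence $\mathsf g(\xi,\xi)=O(t^{-2+C\delta})$. The covector $\pi=dv_j-\xi_0^{-1}(\pa_tv_j)\xi$ has no time component, so $\mathsf g(\pi,\pi)\le0$, and
$$
\xi_aI^a=\frac{\mathsf g(\xi,\xi)}{2\xi_0}(\pa_tv_j)^2-\frac{\xi_0}2\mathsf g(\pi,\pi)\ge-Ct^{-2+C\delta}|\pa v_j|^2.
$$
Since $dW=(\pa_tW)dt-Q^{-1}(\pa_\rho W)\xi$, we obtain from \eqref{veq} and \eqref{r1} that
\begin{multline}\label{wen}
\mathcal E(t)\le C\Lambda^CR^4\ve^2+C\ve\int_{t_0}^t\mathcal E\,\frac{ds}s\\
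+\int_{t_0}^t\!\!\int W\Bigl(\sum_{l\ne j}\gamma_{jl}^{ab}\pa_a\pa_bv_l+\mathcal F_j^1+\mathcal F_j^2+\mathcal F_j^3\Bigr)\pa_tv_j\,dx\,ds.
\end{multline}
We call a contribution to the last integral {\it harmless} if it is $\lea R^4\ve^2$.

{\it Step 2: the off-diagonal terms are harmless.} This is a normal form argument in the spirit of \cite{Sh}. Let $l\ne j$, $\theta=(c_l^2-c_j^2)^{-1}$ and $\psi=\dal_{c_l}v_l$. Since $\pa_t^2v_l=c_l^2\Delta v_l+\psi$, it suffices to treat $X=\pa_i\pa_{i'}v_l$ and $X=\pa_i\pa_tv_l$, with $i,i'\ge1$. In the first case put $\Psi_a=\theta\pa_i\pa_{i'}\Delta^{-1}\pa_av_l$. In the second put
$$
\Psi_0=\theta c_l^2\pa_iv_l,\qquad\Psi'=(\Psi_1,\Psi_2,\Psi_3)=\theta\nabla\pa_i\Delta^{-1}\pa_tv_l.
$$
In both cases $\pa_t\Psi_0-c_j^2\operatorname{div}\Psi'-X$ and $\pa_t\Psi'-\nabla\Psi_0$ have $L^2$ norm $O(\|\psi\|)$. We have the identity
\begin{multline*}
\pa_t\bigl(\Psi_0\pa_tv_j+c_j^2\Psi'\cdot\nabla v_j\bigr)-c_j^2\operatorname{div}\bigl(\Psi'\pa_tv_j+\Psi_0\nabla v_j\bigr)\\
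=(\pa_t\Psi_0-c_j^2\operatorname{div}\Psi')\pa_tv_j+c_j^2(\pa_t\Psi'-\nabla\Psi_0)\cdot\nabla v_j+\Psi_0\dal_{c_j}v_j.
\end{multline*}
Multiply it by $W\gamma_{jl}^{ab}$, whose size is $\lea R^{3/2}t^{-1}$, and integrate. By \eqref{r1}, the boundary terms and the terms containing $\psi$ or $\dal_{c_j}v_j$ are harmless. What remains is bounded by
$$
C\iint|\pa(W\gamma_{jl}^{ab})|\,|\Psi|\,|\pa v_j|\,dx\,ds.
$$
Outside $\bigcup_k\D_k$ the coefficient is $\lea R^{3/2}t^{-3/2+C\delta}$. In $\D_k$ it is $\lea R^{3/2}t^{-1}$, and \eqref{trans} applies to $\Psi$ or to $\pa v_j$, because $k$ differs from $l$ or from $j$. So this integral is harmless too.

{\it Step 3: the terms $\mathcal F^1$ and $\mathcal F^3$.} By hypothesis, $\|W^{1/2}\mathcal F^3\|\lea R\ve t^{-1}$. The part $\Phi|\pa v_j|$ of the bound for $\mathcal F^1$ is absorbed by the first integral in \eqref{wen}. The parts $\Phi|\pa v_l|$ with $l\ne j$ are harmless, as at the end of Step 2.

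{\it Step 4: the term $\mathcal F^2$.} Here $|\mathcal F^2|\les\sum_l|v||\pa^2u_l|$. By \eqref{prod}, \eqref{boot} and \eqref{r2}, the $L^2$ norm of $|v||\pa^2u_l|$ is $O(\ve t^{-1+C\delta})$, and its $L^2$ norm outside $\D_l$ is $O(\ve t^{-5/4+C\delta})$. So the part outside $\D_l$ is harmless. For $l\ne j$ the part in $\D_l$ is harmless by \eqref{trans} for $\pa v_j$. For $l=j$ we use \eqref{frame}, whose error term is harmless. It remains to estimate $t^{-1}\|W^{1/2}v\,\pa_rV\|_{\D_j}$. By \eqref{c1},
$$
|\pa_rV|\les\ve Q^{-1}\jb\rho^{-7/4},\qquad dr=Q\,d\rho.
$$

Where $|\rho|\ge R$ we have $\jb\rho\approx\jb{\sigma_j}$. So this part of $\|W^{1/2}v\,\pa_rV\|_{\D_j}$ is $\lea R^{3/4}R^{-5/4}Y_n$.

Where $|\rho|\le R$ we write $v=\bar v+(v-\bar v)$, with $\bar v$ from Lemma \ref{LY}. Since $W\jb\rho^{-7/2}\lea\jb\rho^{-2}$, the contribution of $\bar v$ is $\lea t\|\bar v\|_{L^2(\Sp^2)}$, with no power of $R$. The average is taken over points with $R\le\rho\le4R$, so
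$$
|v_k-\bar v_k|\le\int_\rho^{4R}|\pa_\rho v_k^*|\,d\rho'.
$$
For $k\ne j$ this gives a contribution $\lea R\|\pa v_k\|_{\D_j}$. For $k=j$ the Schwarz inequality and the monotonicity of $W_0/Q$ give
$$
\frac{W_0}Q|v_j-\bar v_j|^2\le\int_\rho^\infty(1+s_+)^{-3/2}ds\int_{-R}^{4R}\frac WQ|\pa_\rho v_j^*|^2d\rho'.
$$
The function $(1+\rho_+)^{3/2}\jb\rho^{-7/2}\int_\rho^\infty(1+s_+)^{-3/2}ds$ is $O(\jb\rho^{-5/2})$. Hence, for each $\omega$,
$$
\int_{|\rho|\le R}W|v_j-\bar v_j|^2|\pa_rV|^2dr\les\ve^2\int_{|\rho|\le4R}W|\pa_rv_j|^2dr,
$$
with no factor $\Lambda$. Altogether,
$$
\|W^{1/2}v\,\pa_rV\|_{\D_j}\le C\ve\mathcal E^{1/2}+C\Lambda^C\Bigl(R^{-1/2}Y_n+t\|\bar v\|_{L^2(\Sp^2)}+R\sum_{k\ne j}\|\pa v_k\|_{\D_j}\Bigr).
$$

{\it Step 5: conclusion.} Combining Steps 1--4 with Lemma \ref{LY} and \eqref{trans}, we get
$$
\mathcal E(t)\le C\Lambda^CR^4\ve^2+C\ve\int_{t_0}^t\mathcal E\,\frac{ds}s+C\Lambda^C\bigl(R^9\ve+R^{-1/8}E_{0,n}\bigr)\sup_{[t_0,t_*]}\mathcal E^{1/2}.
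$$
Gronwall's lemma gives $\sup\mathcal E^{1/2}\lea R^9\ve+R^{-1/8}E_{0,n}$. Since $W\ge1$, summation over $j$ and $\beta$ proves \eqref{key}.
\end{proof}

We now prove \eqref{goal} by induction on $n$. The bound $E_{0,n}\lea\ve$ is already known for $n=0$, and follows from Lemma \ref{Lkey} for $n\ge1$. Lemma \ref{LY} then gives $Y_n\lea\ve$, and \eqref{Emn} gives $E_{m,n}\lea\ve$ by induction on $m$. Theorem \ref{T1} is proved. \qed

\section{Proof of Theorem \ref{T2}}\label{S6}
Along the curves $d\sigma/ds=c_j^{-1}\lambda_{jj}U_j$, equation \eqref{red} says that $y=\pa_\sigma U_j$ satisfies $y'=\kappa_jy^2$. If $\kappa_j\not\equiv0$, arbitrarily small data blow up. If $\kappa_j\equiv0$, then $y$ keeps its initial value $y_0(\rho,\omega)$ on the curve starting at $\sigma=\rho$, and $\pa\sigma/\pa\rho=\exp(c_j^{-1}\lambda_{jj}y_0s)$. With $\sigma=\rho$ for large $\rho$, this defines a global solution of at most exponential growth, as in \cite{Li92}. So (i) and (ii) are equivalent. Theorem \ref{T1} shows that (ii) implies (iii).

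On a fixed time interval, $\ve^{-1}u\to u^0$ smoothly as $\ve\to0$. Hence
\begin{equation}\label{lin}
\lim_{t\to\infty}\lim_{\ve\to0}\ve^{-1}V^*(t,\rho,\omega)=\pa_\sigma U_j^0(\rho,\omega).
\end{equation}
Suppose that (iii) holds and $\kappa_j(\omega_0)\ne0$. Choose the data and $\rho_0$ so that $\kappa_j(\omega_0)\pa_\sigma U_j^0(\rho_0,\omega_0)=1$.

We repeat Sections \ref{S4} and \ref{S5} with the restriction $T\le e^{3/\ve}$. Only the proof of \eqref{c1} changes. For each cone, $|V|\les\ve$ now follows from (iii) and \eqref{frame}. This gives $|\mu|\les\ve$ and the bound for $|\zeta|_{85}$ as before. In place of \eqref{Vt} we have
\begin{equation}\label{ric}
\pa_tV^*=\kappa_jt^{-1}(V^*)^2+O_*(t^{-2}).
\end{equation}
When this is differentiated, the highest derivative of $V^*$ has the coefficient $2\kappa_jt^{-1}V^*=O(\ve/t)$. The other quadratic terms are products of lower derivatives. Since $\ve\log t\le3$, induction and Gronwall's lemma give \eqref{c1} again. Thus the continuity argument closes, and \eqref{ric} holds up to $t=e^{3/\ve}$, uniformly in $\ve$.

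The function $y=\kappa_j(\omega_0)\ve^{-1}V^*(t,\rho_0,\omega_0)$ satisfies $y'=\ve y^2/t+O(t^{-3/2})$. By \eqref{lin}, there is a fixed $t_2$ such that, for small $\ve$,
$$
y(t)\ge\frac12+\ve\int_{t_2}^ty(s)^2\,\frac{ds}s,\qquad t_2\le t\le e^{3/\ve}.
$$
Then $y$ becomes infinite no later than $t_2e^{2/\ve}$, which is a contradiction. \qed

\section{Proof of Theorem \ref{T3} and Corollary \ref{C4}}\label{S7}
The estimates of Section \ref{S4} now hold for all $t$. Since $\delta$ is arbitrary, it is enough to prove the theorem with $C\delta$ in place of $\delta$.

\begin{proof}[Proof of Theorem \ref{T3} {\rm(1)}]
By \eqref{Vt}, the limit $P_j=\ve^{-1}\lim_{t\to\infty}V^*$ exists, and $V^*=\ve P_j+O(\ve t^{-1+C\delta})$ for $t\ge t_\rho$. With $\rho_j=\rho$, \eqref{as1} follows from \eqref{frame}. The bound for $P_j$ comes from \eqref{c1}, the bound outside $\D_j$ from \eqref{r2}, and the limit as $\ve\to0$ from \eqref{lin}. By \eqref{Q} and \eqref{mu},
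$$
\log Q=\ve c_j^{-1}\lambda_{jj}P_j\log t+O(1),
$$
locally uniformly in $\rho$.

Let $j\in\J$ and $(f_j,g_j)\ne0$. The polynomial $\lambda_{jj}$ is nonzero on a dense subset of $\Sp^2$. For $\omega$ in some open set, $\pa_\sigma U_j^0(\cdot,\omega)$ takes both signs. So for small $\ve$ we have $\lambda_{jj}P_j\ge c_0$ on an open set, where $c_0>0$ is independent of $\ve$. Since $dx=r^2Q\,d\rho\,d\omega$, \eqref{as1} shows that $\|\pa u_j(t)\|^2$ grows at least like $t^{c_0\ve/c_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} {\rm(2)}]
Now $|\mu|\les\ve t^{-1/2+C\delta}$ for each cone. So $Q=Q_\infty+O(t^{-1/3})$ uniformly, with $Q_\infty\approx1$. Put $e_j(\omega)=\int P_j^2Q_\infty\,d\rho$. Then
\begin{equation}\label{flux}
\int_{|\sigma_j|\le t^{1/2}}V^2dr=\ve^2e_j(\omega)+O(t^{-1/3}).
\end{equation}

We first identify the tail. Put $u_k^T(t,x)=Tu_k(Tt,Tx)$. Let $\phi$ be a test function supported in a fixed compact subset of $\{t>0\}$. Let $\phi^\dagger$ solve $\dal_{c_k}\phi^\dagger=\phi$ and vanish for large $t$. On $\{t\ge0\}$ we have $\|\phi^\dagger\|_{C^1}\les\|\phi\|_{C^1}$, and
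$$
\iint u_k^T\phi=\frac1T\iint F_k(s,y)\,\phi^\dagger(s/T,y/T)\,dy\,ds+O(T^{-1})\|\phi\|_{C^1}.
$$
Insert \eqref{dec}, and integrate by parts in the divergence term. By \eqref{decb}, the terms with $G$, $F^{\rm I}$ and $H$ contribute $O(T^{-1+C\delta})\|\phi\|_{C^1}$. For $F^{\rm II}$ we use \eqref{r2} outside the regions $\D_l$, and \eqref{frame} and \eqref{flux} inside them. With $\mathcal U_k$ defined by \eqref{tail}, the result is
$$
\langle u_k^T-\ve^2\mathcal U_k,\phi\rangle=O(T^{-1/3})\|\phi\|_{C^1}.
$$
On compact subsets of $\{t>0,\ 0<r\ne c_kt\}$, \eqref{r2} gives $|\pa u_k^T|\les T^{C\delta}$. Take for $\phi$ a mollifier of width $T^{-1/20}$, whose $C^1$ norm is $O(T^{1/4})$. We find $|u_k^T-u_k^{T'}|\les T^{-1/30}$ on these sets for $T\le T'\le2T$. Hence $\mathcal U_k$ is continuous there, and $u_k^T=\ve^2\mathcal U_k+O(T^{-1/30})$.

Since $\lambda_{jj}=0$, it follows that
$$
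\pa_t\zeta(t,0,\omega)=\ve^2\Theta_j(\omega)t^{-1}+O(t^{-1-1/30}).
$$
Together with $Q\to Q_\infty$, this shows that $\rho+\zeta-\ve^2\Theta_j\log t$ converges to a function $\Sigma(\rho,\omega)$ with $\pa_\rho\Sigma=Q_\infty$. Define $\widetilde P_j$ by $\widetilde P_j(\Sigma(\rho,\omega),\omega)=P_j(\rho,\omega)$. Then $\int\widetilde P_j^2d\sigma=e_j$. All these changes of variable are uniformly bi-Lipschitz, so \eqref{as2} follows from part (1) and dominated convergence.

Finally we use Katayama's criterion \cite[Theorem 2.1]{Ka}. It states that a function $v\in C([0,\infty);\dot H^1)\cap C^1([0,\infty);L^2)$ is asymptotically free for the speed $c_j$ if and only if
$$
\|\pa v-\vec\omega_jr^{-1}P(r-c_jt,\omega)\|\to0\quad\text{for some }P\in L^2(\R\times\Sp^2).
$$
By \eqref{as2}, this holds for $u_j$ exactly when $\widetilde P_j(\sigma-\ve^2\Theta_j(\omega)\log t,\omega)$ converges in $L^2(\R\times\Sp^2)$. On $\{\Theta_j=0\}$ this function is independent of $t$. On $\{\Theta_j\ne0\}$ it has constant norm and tends weakly to zero. So it converges if and only if $\Theta_je_j\equiv0$.
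\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
Here $\J=\emptyset$, $\lambda_{12}=1/(2c_1)$, $\tau_{21}=c_1^2$ and $\tau_{22}=0$. The solution is global by Theorem \ref{T1}, and its energy is bounded by \eqref{as2}. For small $\ve$ we have $e_1\not\equiv0$, by Theorem \ref{T3} (1). The source in \eqref{tail} is a superposition of point sources moving with velocities $c_1\omega'$. So for $|x|<c_2t$ the Li\'enard--Wiechert formula gives
$$
\mathcal U_2(t,x)=\frac{c_1^2}{4\pi c_2}\int_{\Sp^2}\frac{e_1(\omega')\,d\omega'}{\sqrt{(c_2^2t-c_1\omega'\cdot x)^2-(c_2^2-c_1^2)(c_2^2t^2-|x|^2)}}\gtrsim\frac1t\int_{\Sp^2}e_1\,d\omega'.
$$
Therefore $\Theta_1>0$ on $\Sp^2$, and $\Theta_1e_1\not\equiv0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al01} S.~Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001), 597--618.
\bibitem{Al03} S.~Alinhac, An example of blowup at infinity for a quasilinear wave equation, Ast\'erisque 284 (2003), 1--91.
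\bibitem{Ch} D.~Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, Comm. Pure Appl. Math. 39 (1986), 267--282.
\bibitem{DP} Y.~Deng and F.~Pusateri, On the global behavior of weak null quasilinear wave equations, Comm. Pure Appl. Math. 73 (2020), 1035--1099.
\bibitem{HYZ} K.~Hidano, K.~Yokoyama and D.~Zha, Global existence for a system of multiple-speed wave equations violating the null condition, arXiv:1912.03450.
\bibitem{Ho} L.~H\"ormander, Lectures on Nonlinear Hyperbolic Differential Equations, Springer, 1997.
\bibitem{Ka} S.~Katayama, Asymptotic behavior for systems of nonlinear wave equations with multiple propagation speeds in three space dimensions, arXiv:1205.5944.
\bibitem{KaY} S.~Katayama and K.~Yokoyama, Global small amplitude solutions to systems of nonlinear wave equations with multiple speeds, Osaka J. Math. 43 (2006), 283--326.
\bibitem{KSS} M.~Keel, H.~Smith and C.~D.~Sogge, Almost global existence for quasilinear wave equations in three space dimensions, J. Amer. Math. Soc. 17 (2004), 109--153.
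\bibitem{Ke} J.~Keir, The weak null condition and global existence using the $p$-weighted energy method, arXiv:1808.09982.
\bibitem{Kl} S.~Klainerman, The null condition and global existence to nonlinear wave equations, Lectures in Appl. Math. 23 (1986), 293--326.
\bibitem{KS} S.~Klainerman and T.~C.~Sideris, On almost global existence for nonrelativistic wave equations in 3D, Comm. Pure Appl. Math. 49 (1996), 307--321.
\bibitem{KuY} K.~Kubota and K.~Yokoyama, Global existence of classical solutions to systems of nonlinear wave equations with different speeds of propagation, Japan. J. Math. 27 (2001), 113--202.
\bibitem{Li92} H.~Lindblad, Global solutions of nonlinear wave equations, Comm. Pure Appl. Math. 45 (1992), 1063--1096.
\bibitem{Li08} H.~Lindblad, Global solutions of quasilinear wave equations, Amer. J. Math. 130 (2008), 115--157.
\bibitem{LR03} H.~Lindblad and I.~Rodnianski, The weak null condition for Einstein's equations, C. R. Math. Acad. Sci. Paris 336 (2003), 901--906.
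\bibitem{LR10} H.~Lindblad and I.~Rodnianski, The global stability of Minkowski space-time in harmonic gauge, Ann. of Math. 171 (2010), 1401--1477.
\bibitem{MR} J.~Metcalfe and T.~Rhoads, Long-time existence for systems of quasilinear wave equations, arXiv:2203.08599.
\bibitem{Oh} M.~Ohta, Counterexample to global existence for systems of nonlinear wave equations with different propagation speeds, Funkcial. Ekvac. 46 (2003), 471--477.
\bibitem{PS} F.~Pusateri and J.~Shatah, Space-time resonances and the null condition for first-order systems of wave equations, Comm. Pure Appl. Math. 66 (2013), 1495--1540.
\bibitem{Sh} J.~Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, Comm. Pure Appl. Math. 38 (1985), 685--696.
\bibitem{Si} T.~C.~Sideris, Nonresonance and global existence of prestressed nonlinear elastic waves, Ann. of Math. 151 (2000), 849--874.
\bibitem{ST} T.~C.~Sideris and S.-Y.~Tu, Global existence for systems of nonlinear wave equations in 3D with multiple speeds, SIAM J. Math. Anal. 33 (2001), 477--488.
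\bibitem{So} C.~D.~Sogge, Global existence for nonlinear wave equations with multiple speeds, arXiv:math/0202031.
\bibitem{Yo} K.~Yokoyama, Global existence of classical solutions to systems of wave equations with critical nonlinearity in three space dimensions, J. Math. Soc. Japan 52 (2000), 609--632.
\bibitem{Yu} D.~Yu, Asymptotic completeness for a scalar quasilinear wave equation satisfying the weak null condition, Mem. Amer. Math. Soc. 298 (2024).
\end{thebibliography}
\end{document}
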